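\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\DD{\mathbb{D}}
\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}
\def\cN{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\cA{\mathcal{A}}
\def\ft{\mathfrak{t}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dlog}{dlog}

\title{\bf Top Cohomology of Moduli of Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noindent
We study the moduli space of smooth hypersurfaces of degree $d$ in $\PP^n$, for $n \geq 3$.
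Its rational cohomology is known to vanish in low positive degrees. We prove that, for large
$d$, it is nonzero in the highest possible degree, and that the part of top weight has
dimension at least $\exp(c\,d^n)$. The classes are detected near a single nodal hypersurface,
built from Chebyshev polynomials.
\end{abstract}

\section{Introduction}

Smooth hypersurfaces are the first varieties one meets in algebraic geometry, and their
moduli space is easy to write down. One takes all forms of a given degree, discards the singular
ones, and divides by linear changes of coordinates. The topology of the result is much harder to see.
In the small cases that have been worked out, the rational cohomology is almost always that of a point.
This article shows that the picture in large degree is very different.

Let $V$ be the space of complex forms of degree $d$ in $x_0,\ldots,x_n$. The singular forms are the
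zeros of the discriminant $\Delta$, an irreducible polynomial of degree $\delta = (n+1)(d-1)^n$. We set
$$ \cU \,=\, V \backslash \{\Delta = 0\}, \qquad \cM \,=\, \cU/{\rm GL}_{n+1}, \qquad
N \,=\, \dim \cM \,=\, \binom{n+d}{n} - (n+1)^2. $$
The moduli space $\cM$ is affine, so its cohomology vanishes above degree $N$.
Our main result concerns the last degree that is left.

\begin{thm} \label{thm:main}
For each $n \geq 3$ there is a constant $c>0$ such that, for all large $d$,
$$ \dim H^N(\cM,\Q) \,\,\geq\,\, \dim {\rm Gr}^W_{2N} H^N(\cM,\Q) \,\,\geq\,\, \exp(c\,d^n). $$
\end{thm}

Here ${\rm Gr}^W$ refers to Deligne's weight filtration, and $2N$ is the largest weight that can occur.
There is a parallel statement for the space of equations.

\begin{thm} \label{thm:equations}
For each $n \geq 3$ and all large $d$, the rational cohomology of $\,\cU$ in degree $\binom{n+d}{n}$ has
dimension at least $\exp(c\,d^n)$. In particular, $\cU$ is not homotopy equivalent to a cell complex
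of dimension less than $\dim_\C \cU$.
\end{thm}

Milnor's inequality \cite{Milnor}, applied to the equation $s \Delta = 1$, bounds the sum of all Betti
numbers of $\cU$ by $\exp(O(d^n \log d))$. Hence our exponent is optimal up to a factor $\log d$.

The problem of finding the cohomology of $\cU$ was taken up by Vassiliev \cite{Vassiliev}, who
solved it for plane curves of degree at most four and for cubic surfaces. Gorinov \cite{Gorinov} added
plane quintics. Peters and Steenbrink \cite{PS} proved that
\begin{equation} \label{eq:PS}
H^*(\cU,\Q) \,\,\simeq\,\, H^*(\cM,\Q) \otimes H^*({\rm GL}_{n+1},\Q).
\end{equation}
In line with a prediction of Vakil and Wood \cite{VW}, Tommasi \cite{Tommasi} showed that $H^k(\cM,\Q)$ is zero for
$0<k<(d+1)/2$. See \cite{Aumonier} for other ambient varieties and \cite{BG} for a summary of known cases.
Tommasi points out that, among the computed examples, only plane quartics carry an unstable class.
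That class, due to Looijenga \cite{Looijenga}, has top degree and top weight.
We know of no earlier result which gives classes of top degree for $n \geq 3$.
Theorem \ref{thm:main} is an analogue for hypersurfaces of the exponential growth of top weight cohomology
found by Chan, Galatius and Payne \cite{CGP} for moduli of curves. The methods are different.

Our proof revolves around one singular hypersurface, of a type introduced by Chmutov \cite{Chmutov}.
Writing $T$ for the Chebyshev polynomial of degree $d$, its affine equation is
\begin{equation} \label{eq:f}
f \,\,=\,\, T(x_1) + T(x_2) + \cdots + T(x_n) + n-2 .
\end{equation}
Each node of $f$ gives a smooth branch of the discriminant. There are many more nodes than moduli,
so these branches support exponentially many logarithmic $N$-forms. The issue is whether the local cycles
they detect survive in $\cM$. We show that they do, because the number $\mu$ of nodes is still
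small compared to $\delta$. The decisive inequality is $(2n+4)\mu < \delta$.

\begin{example}
Take surfaces of degree $20$ in $\PP^3$. The moduli space has dimension $N = 1755$, the surface (\ref{eq:f})
has $\mu = 2700$ nodes, and $\delta = 27436$. Thus $N < \mu$ and $10 \mu < \delta$.
This only illustrates the numerology. The threshold for $d$ in our proof is much larger.
\end{example}

Here is the plan. Section \ref{sec2} collects the results we quote. Section \ref{sec3} introduces the
nodes of $f$ and finds the forms that vanish on all of them. Section \ref{sec4} bounds from below the degree
of any curve through $f$ in the compactified moduli space. The nodes fall slightly short of spanning all
deformations, and Section \ref{sec5} makes up for this with a second order computation.
In Section \ref{sec6} we count logarithmic forms. Section \ref{sec7} completes the proofs of both theorems.

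\section{Guide to the Tools} \label{sec2}

Throughout, $n \geq 3$ is fixed and $d$ is large. {\em Bounded} and $O(1)$ mean bounded in terms of $n$ alone.
We identify $V$ with the polynomials of degree $\leq d$ in $x_1,\ldots,x_n$.
Homology has rational coefficients, or complex ones when forms are integrated.

\subsection*{Invariant Theory}

The quotient $X = \PP(V)/\!/{\rm SL}_{n+1}$ is a projective variety \cite{MFK}. It carries an ample $\Q$-divisor class $H$
such that, for sufficiently divisible $m$, the sections of $mH$ are the invariants of degree $m$. We have
$\cM = X \backslash \{\Delta = 0\}$.

Choose coordinates $w_0,\ldots,w_n$ and give them integer weights $r_0 \geq \cdots \geq r_n$, not all zero, with sum zero.
Note that $r_0 > 0$ and $r_n \geq -n r_0$. For a nonzero vector $v$ in a representation of ${\rm SL}_{n+1}$, let $\wt(v)$ be the
largest weight occurring in $v$. This is additive on tensor products. The Hilbert--Mumford criterion says that $v$ is
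{\em semistable}, i.e.~some invariant of positive degree is nonzero at $v$, if and only if $\wt(v) \geq 0$ for all such choices.
If $\wt(v)>0$ for all choices then $v$ is {\em stable}.

\subsection*{Positivity}

Let $\fb$ be an ideal sheaf on $X$ whose zero set is one point $o$. For an irreducible curve $C$, let $\ord_C(\fb)$ be the
sum of the orders of $\fb$ along the branches of $C$ at $o$. The next lemma is a standard fact about Seshadri constants
\cite[Sections 1.4 and 5.4]{Laz}.

\begin{lem} \label{lem:sections}
Suppose that $\ord_C(\fb) \leq e\, (H \cdot C)$ for all curves $C$, and let $e'>e$ be rational. For large divisible $m$,
there are invariants of degree $me'$ which lie in $\fb^m$ and have no common zero in $X$ other than $o$.
\end{lem}

\begin{proof}
Let $F$ be the exceptional divisor on the blow-up of $\fb$. By hypothesis, $eH-F$ is nef. Since $aH-F$ is ample for large $a$,
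the class $e'H-F$ is ample. For large divisible $m$, the divisor $m(e'H-F)$ is base point free, and its sections are the sections
of $me'H$ that lie in $\fb^m$.
\end{proof}

\subsection*{Stein Spaces}

Andreotti and Narasimhan \cite{AN} proved that, if $\Omega'$ is a Runge open subset of a Stein manifold $S$ of dimension $D$,
then $H_i(S,\Omega') = 0$ for $i>D$. We use this as follows.

\begin{lem} \label{lem:runge}
Let $F_1,\ldots,F_s$ be regular functions on $\cM$, and let $\Omega$ be open and closed in the set $\{|F_1|<1,\ldots,|F_s|<1\}$.
Then $H_N(\Omega) \to H_N(\cM)$ is injective.
\end{lem}

\begin{proof}
The preimage $\Omega' \subset \cU$ of $\Omega$ is a union of components of an analytic polyhedron, so it is Runge. Hence
$H^D(\cU) \to H^D(\Omega')$ is onto for $D = N+(n+1)^2$. The splitting (\ref{eq:PS}) comes from the Leray--Hirsch theorem, applied to
classes on $\cU$ that restrict to a basis on each orbit \cite[Theorems 2 and 3]{PS}. The same classes split $H^*(\Omega')$.
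Taking the summand that involves $H^{(n+1)^2}({\rm GL}_{n+1})$, we see that $H^N(\cM) \to H^N(\Omega)$ is onto.
\end{proof}

\subsection*{Mixed Hodge Theory}

We need three facts from \cite{Deligne}. Morphisms of mixed Hodge structures are strict for the weight filtration.
Pullbacks, cup products and residues along smooth divisors are such morphisms, up to Tate twists.
Finally, on a smooth variety, the span of the forms $\dlog g_1 \wedge \cdots \wedge \dlog g_k$, where the $g_i$ are
invertible regular functions, injects into ${\rm Gr}^W_{2k} H^k$.

\subsection*{Hyperplane Arrangements}

Let $\cA$ be a central arrangement of rank $\varrho$. We write $b(\cA)$ for the dimension of the span of all $\varrho$-fold
wedge products of the forms $\dlog \ell$, where $\ell$ defines a member of $\cA$. This number is positive, and it does not drop if we add
hyperplanes without changing the rank. It equals the number of bases with no broken circuit (nbc), for any ordering of $\cA$ \cite{OT}.
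We shall use two consequences.

First, if $Z$ is an intersection of members of $\cA$, then $b(\cA) \geq b(\cA_Z)\, b(\cA^Z)$. Here $\cA_Z$ consists of the
members that contain $Z$, and $\cA^Z$ is the arrangement induced on $Z$. Indeed, if $\cA_Z$ is ordered last, then nbc bases of
$\cA^Z$ and $\cA_Z$ combine to nbc bases of $\cA$.
Second, if $\cA$ has $m \geq 2\varrho$ members and any $k+1$ of them are independent, then
\begin{equation} \label{eq:nbc}
b(\cA) \,\,\geq\,\, \binom{m}{k} \Big/ \binom{\varrho}{k} \,\,\geq\,\, 2^k .
\end{equation}
This holds because all $k$-subsets are nbc, and every nbc set extends to an nbc basis \cite{Bjorner}.

\section{A Hypersurface with Many Nodes} \label{sec3}

The Chebyshev polynomials are given by $T_k(\cos\theta) = \cos k\theta$ and $U_k(\cos\theta) = \sin (k+1)\theta/\sin\theta$.
The derivative of $T = T_d$ has the simple roots $\cos(j\pi/d)$ for $1 \leq j \leq d-1$. Let $A$ be the set of roots with $j$ even, and $B$
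the set with $j$ odd. Then $T=1$ on $A$ and $T=-1$ on $B$. We have $|A| = \lfloor (d-1)/2 \rfloor$ and $|B| = \lfloor d/2 \rfloor$.
We call $(A \cup B)^n$ the {\em grid}, and we put $P_B(x) = \prod_{c \in B}(x-c)$.

The hypersurface (\ref{eq:f}) is smooth at infinity. Its singular points are the grid points with exactly one coordinate in $A$,
and they are nodes. The set $\cN$ of nodes is a union of $n$ {\em boxes}, such as $A \times B^{n-1}$. Its size is
$\mu = n|A||B|^{n-1} \leq n(d/2)^n$. Since $f$ has no point of multiplicity above two, it is stable:
\begin{equation} \label{eq:stable}
\wt(f) \,\,\geq\,\, (d-2) r_0 + 2 r_n \,\,\geq\,\, (d-2n-2)\, r_0 .
\end{equation}

Let $E$ be the span of the second partial derivatives of the form $f$. Homogenize $T$ to a binary form $\tilde T(x_0,x)$, and put
$g_0 = \tilde T_{xx}$, $g_1 = \tilde T_{xx_0}$, $g_2 = \tilde T_{x_0x_0}$. The elements of $E$ are
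\begin{equation} \label{eq:E}
u \,=\, \sum_{i=1}^n u_i(x_0,x_i) + \kappa\, d(d-1)(n-2)\, x_0^{d-2}, \qquad u_i \,=\, \alpha_i g_0 + \beta_i g_1 + \kappa g_2 .
\end{equation}
We claim that
\begin{equation} \label{eq:star}
\text{every nontrivial linear combination of $g_0,g_1,g_2$ has degree at least $d-4$ in $x$.}
\end{equation}
Up to scaling, $T = x^d - \frac{d}{4}x^{d-2} + \frac{d(d-3)}{32}x^{d-4} - \cdots$. So $g_1$ has degree $d-3$, while $g_0$ and $g_2$ involve only
exponents of the other parity. Their coefficients of $x^{d-2}$ and $x^{d-4}$ form a matrix with determinant $d^2(d-3)(2d-1)/8 \neq 0$.
This proves (\ref{eq:star}). It follows that $\dim E = 2n+1$, and that the second order operators which kill $f$ are spanned by the
$\partial_i \partial_j$ with $1 \leq i<j \leq n$.

Let $\Gamma$ be the group of projective automorphisms of $\{f=0\}$. It preserves the span of the quadrics $\partial_i\partial_j$. Their zero set, in the space
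of linear forms, is the union of the $n$ pencils $\langle x_0,x_i \rangle$. So each element of $\Gamma$ permutes the affine coordinates and
applies an affine map to each of them. It also permutes the nodes, so these affine maps preserve $A \cup B$.
Hence $\Gamma$ consists of signed permutations of $x_1,\ldots,x_n$, and $|\Gamma|$ is bounded. We let $\Gamma$ act on $V$ so that it fixes $f$.

The tangent space to the ${\rm GL}_{n+1}$-orbit of $f$ is $\ft = \langle x_i \partial_j f : 0 \leq i,j \leq n \rangle$. Its elements vanish at all nodes.
Fix a $\Gamma$-invariant complement $W$, of dimension $N$. By Luna's slice theorem \cite{Luna}, the map $\pi : v \mapsto [f+v]$ identifies
a neighborhood of $0$ in $W$, modulo $\Gamma$, with a neighborhood of $o = [f]$ in $X$.

For small $v \in V$ and $p \in \cN$, let $z_p(v)$ be the critical value of $f+v$ near $p$. The polynomial $\Delta$ is reduced, and hence
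\begin{equation} \label{eq:branches}
\Delta(f+v) \,=\, {\rm unit} \cdot \prod_{p \in \cN} z_p(v), \qquad z_p(v) \,=\, v(p) + \tfrac{1}{2}\langle v,v \rangle_p + O(|v|^3).
\end{equation}
The symmetric bilinear form appearing here is
$$ \langle v,w \rangle_p \,=\, \sum_{l=1}^n \xi^v_l(p)\, \partial_l w(p), \qquad {\rm where} \quad \xi_l^v(p) \,=\, -\frac{\partial_l v(p)}{T''(p_l)} . $$
The vector $\xi^v(p)$ is the velocity of the critical point $p$ as $f$ moves in the direction $v$.

The tangent hyperplanes $\{v(p)=0\}$ of the branches meet in the space
$$ K \,\,=\,\, \{\, v \in W \,:\, v(p) = 0 \text{ for all } p \in \cN \,\}. $$
Linear systems through the nodes of Chebyshev hypersurfaces were studied by Dimca and Sticlaru \cite{DS}. We need explicit generators in degree $d$.
For $b \in \mathbb{N}^n$, put $U_b = \prod_j U_{b_j}(x_j)$ and $\Xi_{b,l} = \frac{1}{d} T_{b_l+1}(x_l) \prod_{j \neq l} U_{b_j}(x_j)$.
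The addition formula for the sine gives
\begin{equation} \label{eq:lambda}
\lambda_b \,:=\, U_b f - \sum_l \Xi_{b,l}\, T'(x_l) \,=\, (n-2)\,U_b - \sum_l U_{d-2-b_l}(x_l) \prod_{j \neq l} U_{b_j}(x_j).
\end{equation}
The first expression shows that $\lambda_b$ vanishes on $\cN$, with velocity $\xi_l = \Xi_{b,l}$. It also shows that $\lambda_b \in \ft$ for $|b| \leq 1$,
since $\partial_0 f = d \cdot f - \sum_l x_l T'(x_l)$.

\begin{lem} \label{lem:kernel}
Every $\lambda \in V$ that vanishes on $\cN$ can be written as
\begin{equation} \label{eq:kernel}
\lambda \,\,=\,\, \tau \,+ \sum_{2 \leq |b| \leq 6} c_b \lambda_b \,+\, \sum_{i<j} P_B(x_i) P_B(x_j)\, q_{ij},
\end{equation}
where $\tau \in \ft$, $c_b \in \C$ and $\deg q_{ij} \leq 1$. In particular, $\dim K$ is bounded.
\end{lem}

\begin{proof}
Call a polynomial {\em reduced} if it has degree $\leq d-2$ in each variable. Reduced polynomials are the same as functions on the grid.
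Division by the $T'(x_i)$ changes $\lambda$ by an element of $\ft$, so we may assume that $\lambda$ is reduced.

On the grid, $\varepsilon_i = T(x_i)$ is a sign, and $\varepsilon_i\, U_{k-1}(x_i) = -U_{d-k-1}(x_i)$. For an integer vector $a$ with $1 \leq a_i \leq d/2$, put
$s_a = \prod_i U_{a_i-1}(x_i)$ and $Z = \{i : a_i = d/2\}$. The functions $s_a \prod_{i \in S} \varepsilon_i$, for all $a$ and all $S$ disjoint from $Z$, form a basis.
Up to sign they are the products of the $U$'s, and their degrees are
$$ D(S) \,\,=\,\, \sum_{i \in S} (d-a_i) + \sum_{i \notin S} a_i - n . $$
The span of these functions for fixed $a$ is preserved by each $\varepsilon_i$, and hence by the indicator function of $\cN$.
So we may assume that $\lambda$ involves just one $a$.

Let $\eta_i = (1+\varepsilon_i)/2$ be the indicator function of $x_i \in A$. Then $\lambda = s_a R$, where $R$ is a multilinear polynomial in the $\eta_i$ with $i \notin Z$.
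Call $S$ {\em allowed} if $D(S) \leq d$. Subsets of allowed sets are allowed, so all monomials in $R$ are indexed by allowed sets.
Each element of $S \cup Z$ contributes at least $d/2$ to $D(S)$. Therefore $|S \cup Z| \leq 2$ when $S$ is allowed.
The vanishing of $\lambda$ on $\cN$ means that $R$ is zero at all unit vectors.

Suppose that $R(0) \neq 0$. Then $\{i\}$ is allowed for every $i \notin Z$. If $Z \neq \emptyset$, this forces $|Z|=1$, and two indices $i,j \notin Z$ give
$D(\{i\}) + D(\{j\}) \geq 3d-2n$, which is impossible. So $Z = \emptyset$. Summing the inequalities $D(\{i\}) \leq d$, we get $(n-2)|a| \leq n^2$.
Thus $b = a-(1,\ldots,1)$ has $|b| \leq 2n/(n-2) \leq 6$, and no pair is allowed. Hence $R$ is a multiple of $\sum_i \eta_i - 1$, which is $f/2$ on the grid.
So $\lambda$ is a multiple of $\lambda_b$.

If $R(0)=0$, then $R$ is a combination of monomials $\eta_i\eta_j$ with $\{i,j\}$ allowed. The reduced polynomial $s_a \eta_i\eta_j$ has degree $\leq d$, and it vanishes
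at the grid points with $x_i \in B$ or $x_j \in B$. So it is divisible by $P_B(x_i)P_B(x_j)$, which has degree at least $d-1$.
\end{proof}

\begin{lem} \label{lem:support}
If $v \in V$ is nonzero at some node, then it is nonzero at $d/3$ nodes or more.
\end{lem}

\begin{proof}
Take a box on which $v \neq 0$, with sides of sizes $m_i \geq (d-2)/2$. Reduce $v$ modulo the equations of the sides, and let $x^a$ be its leading monomial.
The products $x^k v$ with $k_i < m_i - a_i$ are linearly independent functions on the box. So the support of $v$ has size at least
$\prod_i (m_i - a_i) \geq \sum_i m_i - d - n + 1 \geq d/3$.
\end{proof}

\section{Curves through the Chebyshev Point} \label{sec4}

Let $C \subset X$ be an irreducible curve through $o$. Each branch of $C$ at $o$, with local parameter $t$ on the normalization, lifts to a Puiseux series
$v(t) = t^\rho v_0 + \cdots$ in $W$. This lift is unique up to $\Gamma$. We call $v_0 \neq 0$ a {\em direction} of $C$, and we write $\mult(C)$ for the sum of the
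numbers $\rho$ over all branches. Our aim is to bound $\mult(C)$ in terms of $H \cdot C$. Bounds of this kind are often obtained from defining equations of
low degree \cite{IM}. On a quotient, the equations must also pass a stability test.

\begin{lem} \label{lem:covariant}
Let $F$ be an ${\rm SL}_{n+1}$-equivariant polynomial map on $V$, homogeneous of degree $e$, which vanishes to order $k$ at $f$.
Let $F_k$ be its leading Taylor term. If $F_k(v_0) \otimes f^{\otimes s}$ is semistable for some direction $v_0$ of $C$, then
$k \mult(C) \leq (e+s)\,(H \cdot C)$.
\end{lem}

\begin{proof}
Take an invariant $I$ of degree $j>0$ that is nonzero at $F_k(v_0) \otimes f^{\otimes s}$. Then $h \mapsto I(F(h) \otimes h^{\otimes s})$ is an invariant on $V$ of degree $j(e+s)$.
It has order at least $jk\rho$ on every branch, with equality on the given one. In particular it does not vanish on $C$, and we compare degrees.
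\end{proof}

Our bound depends on whether a direction lies in the $\Gamma$-invariant subspace
$$ \Lambda \,\,=\,\, \{\, v \in V \,:\, \partial_i\partial_j v \in E \text{ for } 1 \leq i<j \leq n \,\}. $$
In each of the $n$ boxes we pick one node and draw the $n$ coordinate lines through it. Let $\cC_0$ be the union of these $n^2$ lines.

\begin{lem} \label{lem:Lambda}
Every $v \in \Lambda \backslash \ft$ is nonzero at some node on $\cC_0$, and at $(d/3)^{n-1}$ nodes or more in total.
\end{lem}

\begin{proof}
Write $\partial_1\partial_2 v$ as in (\ref{eq:E}), with $x_0=1$. Then $\partial_1\partial_2\partial_3 v = u_3'(x_3)$. By symmetry this is also a polynomial in $x_2$ alone, so it is constant.
Now (\ref{eq:star}) gives $\alpha_3=\beta_3=\kappa=0$. The same holds for all indices, so $\partial_i\partial_j v = u_i(x_i) + u_j(x_j)$ with $u_i,u_j \in \langle g_0,g_1 \rangle$.
The polynomials $g_0$ and $g_1$ are the derivatives of $T'$ and $d \cdot T - xT'$. Integrating, and restricting to the grid, we find
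\begin{equation} \label{eq:shape}
v \,\,=\,\, \sum_i h_i(x_i) + \sum_{i \neq j} c_{ij}\, x_j\, T(x_i) \qquad \text{on the grid.}
\end{equation}
So the reduction of $v$ lies in the span of the monomials $x_i^k$ and $x_i^k x_j$. The same is true for all elements of $\ft$.

Suppose that $v$ vanishes on $\cN$, and write it as in (\ref{eq:kernel}). If $q_{ij} \neq 0$, then the reduction of $v$ has a monomial divisible by $(x_ix_j)^{|B|}$, which is impossible.
If $c_b \neq 0$, we use $n \geq 3$ to pick $l$ with $|b|-b_l \geq 2$. The basis element $U_{d-2-b_l}(x_l)\prod_{j \neq l} U_{b_j}(x_j)$ then occurs in the reduction of $v$, which is
also impossible. Hence $v \in \ft$, against our assumption.

Thus $v$ is nonzero on some box. By (\ref{eq:shape}), its restriction to that box is a sum of functions of one variable. Such a sum is determined by its values on the $n$ coordinate
lines through a point. Moreover, either it is constant, or there is a coordinate direction in which it is nonconstant on every line. Both claims follow.
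\end{proof}

\begin{prop} \label{prop:curves}
Let $C$ be an irreducible curve through $o$.
\begin{enumerate}
\item If some direction of $C$ is not in $\Lambda$, then $\mult(C) \leq (2n+3)\,(H \cdot C)$.
\item If some direction of $C$ is in $\Lambda$, then $\mult(C) \leq c_1 d\,(H \cdot C)$, where $c_1 = 2 \cdot 3^{n-1}(n+1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with the second part. Let $v_0 \in \Lambda$ be a direction, and suppose it vanishes at $\nu$ nodes. Then $\mu - \nu \geq (d/3)^{n-1}$ by Lemma \ref{lem:Lambda}.
Let $F : V \to {\rm Sym}^\nu V^*$ be the $\nu$th derivative of $\Delta$. It has degree $\delta - \nu$. By (\ref{eq:branches}), it vanishes to order $\mu-\nu$ at $f$, and $F_{\mu-\nu}(v_0)$
is a nonzero multiple of the product of the $\nu$ evaluations that kill $v_0$. All weights of $V^*$ are at least $-dr_0$. By (\ref{eq:stable}), the tensor
$F_{\mu-\nu}(v_0) \otimes f^{\otimes 2\nu}$ is semistable. Lemma \ref{lem:covariant} gives $(\mu-\nu)\mult(C) \leq 2\delta\, (H \cdot C)$, as needed.

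For the first part, consider the map that sends a second order operator $D$ to the form $Dh$. Let $F(h)$ be its exterior power of order $2n+2$.
Then $F$ has degree $2n+2$, and $F(f)=0$ because $\dim E = 2n+1$. Let $\mathbf{e}$ generate $\bigwedge^{2n+1} E$. All values of the linear map $F_1(v_0)$ have the shape
$\mathbf{e} \wedge u$, and these values include $\mathbf{e} \wedge \partial_i\partial_j v_0$. So $F_1(v_0) \neq 0$ for $v_0 \notin \Lambda$. The weights on the source of $F_1(v_0)$ have size $O(1)\,r_0$.
By (\ref{eq:stable}) and Lemma \ref{lem:covariant} with $s=1$, it suffices to prove that
\begin{equation} \label{eq:plucker}
\wt(\mathbf{e} \wedge u) \,\geq\, -O(1)\, r_0 \qquad \text{for all forms } u \notin E \text{ of degree } d-2.
\end{equation}

We claim that, for any linear space $\Pi \subset \PP^n$ of dimension $j<n$, vanishing to order $4$ along $\Pi$ imposes at least $2j+2$ conditions on $E$.
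Indeed, if the form (\ref{eq:E}) vanishes to order $4$, then each of its derivatives $u_i' = \partial_i u_i$ vanishes to order $3$ along $\Pi$.
Suppose first that $\Pi \subset \{x_0=0\}$. At least $j+1$ of the $x_i$ are nonzero on $\Pi$. For each of them, (\ref{eq:star}) forces $\alpha_i = \beta_i = \kappa = 0$.
Otherwise, let $J$ be the set of $i$ such that $x_i/x_0$ is nonconstant on $\Pi$, so $|J| \geq j$. For $i \in J$ we get $\alpha_i = \beta_i = \kappa = 0$. For $i \notin J$,
the polynomial $u_i'$ has a double root at a prescribed point. This gives a condition on $(\alpha_i,\beta_i,\kappa)$ which involves $\alpha_i$, because $g_0' = T'''$ has simple roots.
The number of conditions is at least $n+|J|+1 \geq 2j+2$ if $J \neq \emptyset$, and at least $n$ if $J = \emptyset$. The claim follows.

Call a monomial of degree $d-2$ {\em $j$-good} if it has degree $\leq 3$ in $w_{j+1},\ldots,w_n$. Its weight is at least $(d-2)r_j - O(1)\,r_0$.
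By the claim, the coefficients of the $j$-good monomials have rank at least $2j+2$ as functionals on $E + \C u$. This is also true for $j=n$.
Hence we can successively select two $j$-good monomials for each $j = 0,\ldots,n$, so that all $2n+2$ coefficients are independent on $E + \C u$.
The corresponding Pl\"ucker coordinate of $\mathbf{e} \wedge u$ is nonzero. Its weight is at least $2(d-2)\sum_j r_j - O(1)\,r_0$, and $\sum_j r_j = 0$. This proves (\ref{eq:plucker}).
\end{proof}

\section{Conics, Ladders, and Moving Nodes} \label{sec5}

The linear parts of the functions $z_p$ do not see the space $K$. We now show that their quadratic parts do. It will be important that only $O(d)$ nodes are needed for this.

A {\em dependency} of a set $I \subset \cN$ is a vector $\varphi \in \C^I$ with $\sum_p \varphi_p v(p) = 0$ for all $v \in V$. We write
$\langle v,w \rangle_\varphi = \sum_p \varphi_p \langle v,w \rangle_p$. Note that
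\begin{equation} \label{eq:trivial}
\langle \tau,w \rangle_\varphi \,=\, 0 \qquad \text{if } \tau \in \ft \text{ and } w \text{ vanishes on } I.
\end{equation}
Indeed, $\tau = Df$ for a combination $D$ of the $x_i\partial_j$. In affine coordinates, $D = \sum_l \zeta_l \partial_l + \zeta_0$ with polynomials $\zeta_l$.
Then $\xi^\tau_l = -\zeta_l$ on $\cN$, so $\langle \tau,w \rangle_p = -(Dw)(p)$ for $p \in I$, and $Dw \in V$.
We record that $\zeta_l$ has degree at most one in the variables other than $x_l$.

Our dependencies come from the following curves. Choose distinct indices $i,j,l$, a set $S \subset B$ of size four, and an odd integer $0<a<d$. Fix all coordinates
other than $x_i,x_j,x_l$ at values in $B$. The resulting {\em ladder} is the union of the four parallel conics
\begin{equation} \label{eq:conic}
x_i \,=\, \cos(\theta + a\pi/d), \qquad x_j \,=\, \cos\theta, \qquad x_l \,=\, c \qquad (c \in S).
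\end{equation}
Each conic carries $2d-4$ nodes. They are given by the multiples $\theta$ of $\pi/d$, except for the four at which $x_i$ or $x_j$ is $\pm 1$.
Polynomials of degree $\leq e$ restrict on the conic to precisely the Laurent polynomials in $\chi = \exp(\sqrt{-1}\,\theta)$ with exponents between $-e$ and $e$.
There is a nonzero combination $\psi$ of the $2d-4$ evaluations which kills $\chi^k$ for all $|k| \leq d-3$. By Vandermonde's determinant, $\psi(\chi^{\pm(d-2)}) \neq 0$.

Put $G(x_l) = \prod_{c \in S}(x_l-c)$. A third divided difference in $x_l$ lowers the degree by three. Therefore the functional
$v \mapsto \sum_{c \in S} \psi(v|_{x_l=c})/G'(c)$ is a dependency $\varphi$ of the nodes on the ladder. For any polynomial $h = h(x_i,x_j)$, we find
\begin{equation} \label{eq:pairing}
\langle \lambda,\, G h \rangle_\varphi \,=\, \psi(h \Psi), \qquad {\rm where} \quad \Psi \,=\, \sum_{c \in S} \xi^\lambda_l |_{x_l=c} .
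\end{equation}

\begin{lem} \label{lem:ladder}
Let $0 \neq \lambda \in K$, and let $\cC'$ be a union of boundedly many affine lines and conics. There is a ladder, whose closure in $\PP^n$ is disjoint from that of $\cC'$,
and a polynomial $h(x_i,x_j)$ of degree $\leq d-4$, such that $\psi(h\Psi) \neq 0$.
\end{lem}

\begin{proof}
Write $\lambda$ as in (\ref{eq:kernel}), and set $q_{ji} = q_{ij}$. At the nodes whose coordinates other than $x_i,x_j$ lie in $B$, we have
\begin{equation} \label{eq:velocity}
\xi^\lambda_l \,\,=\,\, -\zeta_l \,+\, \sum_b c_b\, \Xi_{b,l} \,-\, \frac{P_B'(x_l)}{T''(x_l)} \bigl( P_B(x_i)\, q_{il} + P_B(x_j)\, q_{jl} \bigr).
\end{equation}
View this as a polynomial in $(x_i,x_j)$, depending on a point of $B^{n-2}$. Its degree is at most $|B|+1$.
We can choose $i,j,l$ so that the degree is at least two outside the zero set of a nonzero polynomial of bounded degree on $B^{n-2}$.
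If some $q_{il}$ is nonzero, this is clear for any third index $j$. Otherwise some $c_b$ is nonzero, and we choose distinct $i,j,l$ with $b_i+b_j \geq 2$.
This works because the $\Xi_{b,l}$ are, up to a common scalar, distinct members of a product basis.

Fix suitable values for the coordinates other than $x_i,x_j,x_l$. We can then find five values $c \in B$ for $x_l$ such that (\ref{eq:velocity}) has degree at least two, and
such that the corresponding plane contains no component of $\cC'$. Some four of these five polynomials have a sum $\Psi$ of degree $e \geq 2$. This defines $S$.

It remains to choose $a$. On the conic (\ref{eq:conic}), the coefficient of $\chi^{\pm e}$ in $\Psi$ is $2^{-e}$ times the value of the top form of $\Psi$ at
$(\exp(\pm\sqrt{-1}\,a\pi/d),1)$. Both coefficients vanish for at most $e/2 \leq d/4+1$ of the $\lfloor d/2 \rfloor$ choices of $a$. The closures of our four planes meet the closure of $\cC'$
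in boundedly many points. Each of these excludes at most two values of $a$, since the conic has the equation
$x_i^2+x_j^2-2\cos(a\pi/d)\,x_ix_j = \sin^2(a\pi/d)\,x_0^2$. So a good value of $a$ exists. Choose the sign for which $\chi^{\pm e}$ occurs in $\Psi$, and let $h$ restrict to
$\chi^{\pm(d-2-e)}$. Then $h\Psi$ is a nonzero multiple of $\chi^{\pm(d-2)}$ plus terms that are killed by $\psi$.
\end{proof}

\begin{prop} \label{prop:second}
There is a curve $\cC \supset \cC_0$, which is a union of $\cC_0$ and boundedly many ladders, with the following property. For any node $p_0 \notin \cC$, there is $w \in W$,
vanishing on $p_0$ and on $I = \cN \cap \cC$, such that the functionals $\langle \,\cdot\,,w \rangle_\varphi$ span $K^*$ as $\varphi$ runs over the dependencies of $I$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:ladder} repeatedly, each time to some $\lambda$ that is killed by the functionals $\psi(h\Psi)$ found so far. After $k = \dim K$ steps, we have ladders
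$\cC_1,\ldots,\cC_k$, with polynomials $G_s$ and $h_s$, whose functionals (\ref{eq:pairing}) form a basis of $K^*$. The closures of $\cC_0,\cC_1,\ldots,\cC_k$ are pairwise disjoint.
Let $\cC$ be their union.

Fix $s \geq 1$. Let $\mathcal{I}$ be the product of the homogeneous ideals of the components of $\cC_s$. Let $\mathcal{J}$ be the product of the ideals of $p_0$ and of all other components of $\cC$.
The ideal $\mathcal{I} + \mathcal{J}^2$ is generated in bounded degree and has no zeros in $\PP^n$. By Macaulay's bound, it contains all forms of degree $d-4$.
So there is a form $h_s' \in \mathcal{J}^2$ of that degree which agrees with $h_s$ on $\cC_s$. The form $\sum_s G_s h_s'$ vanishes on $\cC$ and at $p_0$, and along $\cC_s$ it has the same gradient as $G_sh_s$.
We take $w$ to be its component in $W$. By (\ref{eq:trivial}), this last step does not change the functionals on $K$.
\end{proof}

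\section{Logarithmic Forms} \label{sec6}

We now replace the discriminant near $f$ by a weighted tangent cone, and we count forms on its complement.
Fix $\cC$ and $I$ as in Proposition \ref{prop:second}, so $|I| = O(d)$. Only $O(d^{n-1})$ nodes are fixed by a nontrivial element of $\Gamma$. Hence we can choose a node $p_0$
with trivial stabilizer whose orbit $\Gamma p_0$ avoids $\cC$. Put
$$ I_0 \,=\, I \cup \{p_0\} \qquad {\rm and} \qquad L \,=\, \{\, w \in W : w \text{ vanishes on } I_0 \,\}. $$
Both $\cC$ and $\cC \cup \{p_0\}$ are cut out by equations of bounded degree. Therefore $p_0$ occurs in no dependency of $I_0$, and no node outside $I_0$ is a common zero of $L$.

Let $p_0,p_1,\ldots,p_r$ be a maximal subset of $I_0$ without dependencies. Write $W = L \oplus L'$, with the coordinates $y_i = v(p_i)$ on $L'$.
Near the origin, the zero set of $z_{p_0},\ldots,z_{p_r}$ is the graph of a holomorphic map $L \to L'$ that vanishes to order two. Let $\sigma$ be its Taylor polynomial of degree
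$M = c_1 |\Gamma|\, d$, with $c_1$ as in Proposition \ref{prop:curves}. We rescale $W$ by the polynomial maps
$$ \rho_t(w,y) \,\,=\,\, t w + \sigma(tw) + t^M y \qquad (w \in L,\,\, y \in L'). $$
For each node $p$, write $z_p(\rho_t(w,y)) = t^{e_p}\, \bar z_p(w,y) + O(t^{e_p+1})$ with $\bar z_p \neq 0$. From (\ref{eq:branches}) we read off three cases.
\begin{enumerate}
\item[(a)] If $p \notin I_0$, then $e_p = 1$ and $\bar z_p = w(p)$.
\item[(b)] If $p = p_i$, then $e_p = M$ and $\bar z_p = y_i$.
\item[(c)] Otherwise there is a dependency $\varphi^p$ which expresses $v(p)$ as $\sum_{i \geq 1} k_i\, v(p_i)$, where the $k_i$ are not all zero. Then
$z_p(\rho_t(w,y)) = z_p(\rho_t(w,0)) + t^M \sum_{i \geq 1} k_i y_i + O(t^{M+1})$. So $e_p \leq M$, and $\bar z_p$ does not involve $y_0$.
If the quadric $\frac12 \langle w,w \rangle_{\varphi^p}$ is nonzero on $L$, then it equals $\bar z_p$.
\end{enumerate}
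In particular, the variable $y_0$ occurs only in $\bar z_{p_0}$. The discriminant satisfies
\begin{equation} \label{eq:order}
\Delta(f+\rho_t(w,y)) \,=\, {\rm const} \cdot t^e \prod_p \bar z_p \,+\, O(t^{e+1}), \qquad e \,\leq\, \mu + M|I_0| \,=\, \mu + O(d^2).
\end{equation}
Our local model is the affine variety $\cU_0 = W \backslash \{\prod_p \bar z_p = 0\}$. Any set $J$ of $N$ nodes gives forms
$$ \omega_J \,=\, \bigwedge_{p \in J} \dlog z_p \qquad {\rm and} \qquad \bar\omega_J \,=\, \bigwedge_{p \in J} \dlog \bar z_p . $$
We call $J$ {\em admissible} if $J \cap \Gamma p_0 = \{p_0\}$. This condition will break the symmetry of $f$.

\begin{prop} \label{prop:count}
The forms $\bar\omega_J$ with $J$ admissible span a space of dimension at least $\exp(c\,d^n)$, for some $c>0$ that depends only on $n$.
\end{prop}

\begin{proof}
The $\varphi^p$ span the dependencies of $I$. By Proposition \ref{prop:second}, there are $k = \dim K$ nodes $q_1,\ldots,q_k$ of type (c) whose $\bar z_{q_i}$ are quadrics on $L$,
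with differentials that restrict to a basis of $K^*$ at some point of $L$. Let $\cA$ be the arrangement in $L/K$ defined by the nodes outside $I_0 \cup \Gamma p_0$.
It has full rank by Lemma \ref{lem:support}. Let $J$ consist of $p_0,\ldots,p_r,q_1,\ldots,q_k$ and a basis of $\cA$. Then $J$ is admissible, and $\bar\omega_J$ is the product of the top form of that basis
with the fixed form $\bigwedge_i \dlog y_i \wedge \bigwedge_i \dlog \bar z_{q_i}$. This product is injective on top forms of $L/K$. Hence our span has dimension at least $b(\cA)$.

To estimate $b(\cA)$, let $P$ be a product of boundedly many factors $x_i - {\rm const}$ which vanishes on $\cC \cup \Gamma p_0$. Deleting their roots from the sides of $A \times B^{n-1}$, we get a box
$S_1 \times \cdots \times S_n$ of nodes on which $P$ has no zeros, with $|S_i| \geq d/2 - O(1)$. Write $S_i = \{s_{i0},s_{i1},\ldots\}$. For $a \in \mathbb{N}^{n-1}$ with $a_i < |S_i|$, put
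$$ \ell_a \,=\, \{s_{1a_1}\} \times \cdots \times \{s_{n-1,a_{n-1}}\} \times S_n \qquad {\rm and} \qquad \Theta_a \,=\, \prod_{i<n}\, \prod_{j<a_i} (x_i - s_{ij}). $$
The polynomial $\Theta_a$ is nonzero on $\ell_{a'}$ if $a \leq a'$ coordinatewise, and it is zero there otherwise. Order the vectors $a$ linearly, refining their degree $|a|$.
Let $L_a \subset L$ be the subspace that vanishes on all earlier $\ell_{a'}$. The spaces $L_a/K$ form a chain of intersections of members of $\cA$.

We examine the restriction of $L_a$ to $\ell_a$. On the box, each $v \in V$ has a Newton expansion $\sum_{a'} \Theta_{a'} h_{a'}(x_n)$ with $\deg h_{a'} \leq \min(d-|a'|,|S_n|-1)$.
For $v \in L_a$, the earlier $h_{a'}$ vanish by induction. So $v$ restricts on $\ell_a$ to a polynomial of degree at most $d-|a|$.
Conversely, if $\deg h \leq d-|a|-\deg P$, then the component of $P\,\Theta_a\, h(x_n)$ in $W$ lies in $L_a$.
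Thus $\ell_a$ defines an arrangement on $L_a$ of rank at most $d-|a|+1$, in which any $d-|a|-\deg P+1$ members are independent.

If $0.8\,d \leq |a| \leq 0.9\,d$, then (\ref{eq:nbc}) applies to this arrangement with $k = \lfloor d/20 \rfloor$. Since $n \geq 3$, the number of such $a$ is at least a positive constant times $d^{n-1}$.
We now apply the inequality $b(\cA) \geq b(\cA_Z)\,b(\cA^Z)$ repeatedly along our chain. Each such $a$ contributes a factor of at least $2^{\lfloor d/20 \rfloor}$, and the result follows.
\end{proof}

\section{From Local to Global} \label{sec7}

It remains to see that the cycles in our local model survive in $\cM$. Fix a small $\Gamma$-invariant open ball $\DD \subset W$, such that the slice theorem and (\ref{eq:branches}) hold on a neighborhood of its closure.

\begin{prop} \label{prop:omega}
There is an open set $\Omega \subset \pi(\DD) \cap \cM$ such that $H_N(\Omega) \to H_N(\cM)$ is injective, and such that, for every compact $Z \subset \cU_0$, the image
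$\pi(\rho_t(Z))$ lies in $\Omega$ for all small $t \neq 0$.
\end{prop}

\begin{proof}
Put $g = |\Gamma|$. In the ring of holomorphic germs at $0 \in W$, with maximal ideal $\mathfrak{m}$, consider the $\Gamma$-invariant ideal
$$ \fa \,\,=\,\, \mathfrak{m}^M \,+\, \prod_{\gamma \in \Gamma} \gamma^* \langle z_{p_0},\ldots,z_{p_r} \rangle . $$
The norms $\prod_\gamma \gamma^* h$ of the elements $h \in \fa$ generate an ideal $\fb$ at $o \in X$. It is primary to the maximal ideal, and hence algebraic.
Along any branch, the order of $\fb$ is $g$ times that of $\fa$. We claim that all curves $C$ through $o$ satisfy
\begin{equation} \label{eq:nef}
\ord_C(\fb) \,\,\leq\,\, g M (2n+3)\,(H \cdot C).
\end{equation}
We always have $\ord_C(\fb) \leq gM \mult(C)$. So (\ref{eq:nef}) follows from the first part of Proposition~\ref{prop:curves}, unless all directions of $C$ lie in $\Lambda$.
In that case, by Lemma \ref{lem:Lambda}, every $\Gamma$-translate of a direction is nonzero at one of $p_0,\ldots,p_r$. So $\fa$ has order at most $g\rho$ on a branch of order $\rho$.
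The second part of Proposition \ref{prop:curves} now gives $\ord_C(\fb) \leq g^2 c_1 d\,(H \cdot C) = gM\,(H \cdot C)$. This proves (\ref{eq:nef}).

By Lemma \ref{lem:sections}, there are invariants $s_j \in \fb^m$ of degree $mgM(2n+4)$ with no common zero other than $o$. They define regular functions on $\cM$:
$$ F_j \,\,=\,\, s_j^{\,\delta} \,\big/\, \Delta^{mgM(2n+4)} . $$
For $v$ on the sphere $\partial\DD$, the numbers $\max_j |s_j(f+v)|$ are bounded away from zero, and $\Delta(f+v)$ is bounded. So, for small $\epsilon>0$, the set $\{\max_j |F_j| < \epsilon\}$ avoids $\pi(\partial\DD)$.
Its intersection $\Omega$ with $\pi(\DD)$ is therefore open and closed in it. By Lemma \ref{lem:runge}, the map $H_N(\Omega) \to H_N(\cM)$ is injective.

On $\rho_t(Z)$, the elements of $\fa$ are $O(t^M)$, so the $s_j$ are $O(t^{mgM})$. By (\ref{eq:order}), $|\Delta|$ is bounded below there by a constant times $|t|^e$.
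Hence $F_j$ tends to zero on $\pi(\rho_t(Z))$, provided that $(2n+4)\,e < \delta$. We have
$$ (2n+4)\, e \,\leq\, \frac{n(2n+4)}{2^n}\, d^n + O(d^2) \qquad {\rm and} \qquad \delta \,=\, (n+1)\,d^n + O(d^{n-1}). $$
The leading coefficient on the left is $15/4$ for $n=3$, and it decreases with $n$. So it is less than $n+1$, and the inequality holds for large $d$.
\end{proof}

All ingredients for our two theorems are now in place.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the smooth affine variety
$$ \widetilde\cU \,\,=\,\, \{\, (t,u) \in \C \times W \,:\, t^{-e} \Delta(f+\rho_t(u)) \neq 0 \,\}. $$
By (\ref{eq:order}), the divisor $\{t=0\}$ in $\widetilde\cU$ is $\cU_0$. On its complement we have the morphism $\Phi(t,u) = [f+\rho_t(u)]$ to $\cM$. Let $\vartheta$ be the class of $\dlog(t)/2\pi\sqrt{-1}$. The map
$$ {\rm sp} \,:\, H^N(\cM) \,\to\, H^N(\cU_0), \qquad \alpha \,\mapsto\, {\rm Res}_{t=0}\,(\vartheta \cup \Phi^*\alpha) $$
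is a morphism of mixed Hodge structures. The tube over an $N$-cycle $Z$ in $\cU_0$ is the product of $Z$ with a small circle in the $t$-plane.
Therefore the value of ${\rm sp}(\alpha)$ on $Z$ is, up to sign, the value of $\alpha$ on $Z_t = \pi(\rho_t(Z))$ for small $t \neq 0$.

We claim that the image of ${\rm sp}$ contains the class of $\bar\omega_J$ for every admissible $J$. Suppose that $Z$ is annihilated by that image. We must show that $\int_Z \bar\omega_J = 0$.
The cycle $Z_t$ is zero in $H_N(\cM)$. By Proposition \ref{prop:omega}, it is zero in $H_N(\Omega)$, and hence in the homology of $\pi(\DD) \cap \cM$.
The latter space is the quotient of $\DD \backslash \{\prod_p z_p = 0\}$ by $\Gamma$. So every closed $\Gamma$-invariant $N$-form on this complement has period zero on $\rho_t(Z)$.
The group $\Gamma$ permutes the forms $\dlog z_p$, and thus
$$ 0 \,\,=\,\, \int_{\rho_t(Z)} \sum_{\gamma \in \Gamma} \gamma^* \omega_J \,\,=\,\, \sum_{\gamma \in \Gamma} \int_Z \rho_t^*\, \omega_{\gamma J}
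\,\,\longrightarrow\,\, \sum_{\gamma \in \Gamma} \int_Z \bar\omega_{\gamma J} \qquad {\rm as} \quad t \to 0. $$
Here $\gamma J$ is ordered like $J$. If $\gamma \neq 1$, then $p_0 \notin \gamma J$, because $J$ is admissible and $p_0$ has trivial stabilizer.
In that case the $N$ polynomials $\bar z_p$ with $p \in \gamma J$ do not involve $y_0$, and so $\bar\omega_{\gamma J} = 0$. Only the term $\gamma=1$ remains. This proves the claim.

The span of the forms $\bar\omega_J$ injects into ${\rm Gr}^W_{2N} H^N(\cU_0)$. By strictness, the part coming from admissible $J$ lies in the image of ${\rm Gr}^W_{2N} H^N(\cM)$.
Proposition \ref{prop:count} now gives the bound $\exp(c\,d^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equations}]
The cohomology of ${\rm GL}_{n+1}$ is one-dimensional in its top degree $(n+1)^2$. By (\ref{eq:PS}), the cohomology of $\cU$ in degree $N+(n+1)^2 = \binom{n+d}{n}$
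is isomorphic to $H^N(\cM)$. The claim follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
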